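# Thick tensor ideals of representations of affine group schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any affine group scheme over a field of characteristic $p>0$. We compute the Balmer spectrum of the bounded derived category of finite-dimensional $G$-modules and classify its thick tensor ideals. For $GL_n$ the answer is given by infinite sequences of commuting $p$-nilpotent matrices. We also determine which sets are supports of finite-dimensional modules, which solves Friedlander's realization problem for such modules.

## 1. Introduction

Let $k$ be a field of characteristic $p>0$ and $G$ an affine group scheme over $k$. Let $\mathcal K(G)=D^b(\operatorname{rep}G)$ be the bounded derived category of finite-dimensional $G$-modules. Write $\langle Y\rangle$ for the thick tensor ideal generated by $Y$. We determine all thick tensor ideals of $\mathcal K(G)$.

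### Previous results

* For finite groups the classification is due to Benson, Carlson and Rickard [BCR97]. For finite group schemes it is due to Friedlander and Pevtsova [FP07] and Benson, Iyengar, Krause and Pevtsova [BIKP]. Lau [La] recently extended it to finite flat affine groupoids. In all these cases the spectrum is that of the cohomology ring. This cannot hold in general, since $H^*(G,k)=k$ for connected reductive $G$.
* For connected linear algebraic groups, Friedlander [Fr] defined supports using the Frobenius kernels $G_{(r)}$. He classified the "$(r)$-complete" ideals in terms of those subsets that occur as supports. He left open which subsets these are, and pointed to the lack of an analogue of Carlson's realization theorem.
* Litterell [Li] proved Palmieri's thick subcategory conjecture for the mod 2 Steenrod algebra, which corresponds to one group scheme of infinite type. At odd primes, Palmieri [Pa] has proved nilpotence and $F$-isomorphism theorems, using unpublished work of Burklund, Levy and Pstrągowski.

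To my knowledge, the classification was not known even for $SL_2$.

### New results

In §2 we define an affine cone $\mathcal V(G)$ of generalized one-parameter subgroups $\varphi(t)$ of $G$. Their coordinates are infinite series in fractional powers of $t$. The coefficient $u$ of $t^1$ acts on every $G$-module and satisfies $u^p=0$. For a point $\varphi$ with values in a field $K$, put
$$\mathcal P_\varphi=\{X\in\mathcal K(G): X_K\text{ is perfect over }K[u]/u^p\},\qquad \operatorname{supp}X=\{\varphi: X\notin\mathcal P_\varphi\}.$$
A subset of $\mathcal V(G)$ is *invariant* if its geometric points are stable under conjugation and multiplication by scalars. A closed subset is *finitely defined* if it is cut out in $\mathcal V(G)$ by finitely many equations.

**Theorem A.** *Let $G$ be any affine group scheme over $k$.*

1. *$X\in\langle Y\rangle$ if and only if $\operatorname{supp}X\subseteq\operatorname{supp}Y$.*
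2. *The supports of objects of $\mathcal K(G)$ are exactly the finitely defined closed invariant subsets of $\mathcal V(G)$. Each is the support of a finite-dimensional module.*
3. *Support gives a bijection between thick tensor ideals of $\mathcal K(G)$ and unions of such subsets.*
4. *The map $\varphi\mapsto\mathcal P_\varphi$ is a surjection $\mathcal V(G)\to\operatorname{Spc}\mathcal K(G)$. Taking preimages identifies closed subsets of the spectrum with closed invariant subsets of $\mathcal V(G)$. In particular, $\mathcal P_\varphi\subseteq\mathcal P_\psi$ if and only if $\varphi$ lies in the smallest closed invariant subset containing $\psi$.*

For $GL_n$, the points of $\mathcal V(G)$ are the sequences $(C_0,C_1,\dots)$ of commuting matrices with $C_j^p=0$. Section 7 treats this case and gives applications to Frobenius kernels and to the algebra of Steenrod reduced powers.

Call a group scheme *elementary* if it is isomorphic to a closed subgroup scheme of some $\mathbb G_a^d$. Part (1) rests on the following extension of the detection theorems of [Qu, SFB, Be, Su] to groups of positive dimension.

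**Theorem B.** *Let $G$ be of finite type. A morphism in $\mathcal K(G)$ is tensor-nilpotent if it becomes so on every elementary subgroup of $G_K$, for every algebraically closed extension $K/k$.*

### Method

Our reduction to elementary subgroups loosely adapts an idea of Balmer and Sanders [BS, §4]. They cover the spectrum by induction on subgroups: a prime either comes from a proper subgroup, or survives the localization that kills the orbits $G/H_+$. They then separate primes using ring objects whose supports are computed by fixed points.

Here the orbits $\mathcal O(G/H)$ are usually infinite-dimensional. In our reduction, we replace them by finite truncations and show that only elementary groups contribute new primes (§3). Our realization of supports resembles their second step: we use endomorphism algebras of equivariant bundles on projective schemes, and prove a fixed-point theorem for their supports (§§5–6).

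**Conventions.** $K$ denotes an algebraically closed extension of $k$. Subgroups are closed subgroup schemes, and "ideal" means thick tensor ideal. Since $\mathcal K(G)$ is rigid, all ideals are radical. We have $\operatorname{Hom}(\mathbf 1,Y[i])=H^i(G,Y)$, and these groups commute with field extension.

## 2. One-parameter subgroups and supports

### 2.1. The group $\Gamma$

Each $a\in\mathbb Z[1/p]\cap[0,p)$ has a finite expansion $a=\sum_{j\ge0}a_jp^{-j}$ with $0\le a_j<p$. Put $|a|=\sum a_j$. We shall use the following finiteness property.

**(F)** *A given number $c>0$ is a sum of at most $N$ integral powers of $p$ in only finitely many ways.*

Indeed, the largest term lies between $c/N$ and $c$, and we can induct on $N$.

Let $K\langle t\rangle$ be the set of formal sums $\sum c_at^a$ such that $|a|$ is bounded on the support. Set $t^c=0$ for $c\ge p$. By (F) and the inequality $|a+b|\le|a|+|b|$, this is a commutative algebra. Its $p$-th power map is computed term by term.

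Let $D=K[u_0,u_1,\dots]/(u_j^p)$, with basis $u^{[a]}=\prod_j u_j^{a_j}/a_j!$. We write $u=u_0$. On a $D$-module $V$ of dimension $n$, every product of $n$ of the $u_j$ vanishes. Hence the matrix
$$\varphi_V(t)=\sum_a u^{[a]}t^a=\prod_{j\ge0}\exp(t^{1/p^j}u_j)$$
has entries in $K\langle t\rangle$. Here $\exp$ is the exponential truncated below degree $p$.

A matrix $\varphi=\sum\varphi_at^a$ over $K\langle t\rangle$ has this form if and only if
$$\varphi(0)=1,\qquad \varphi(s+t)=\varphi(s)\varphi(t),\tag{2.1}$$
where $(s+t)^{1/p^j}=s^{1/p^j}+t^{1/p^j}$. Indeed, by Lucas' theorem, (2.1) says that the $\varphi_a$ have the multiplication table of the $u^{[a]}$.

Condition (2.1) is preserved by tensor products. So the coalgebra of matrix coefficients of finite-dimensional $D$-modules, embedded in $K\langle t\rangle$ by $h\mapsto\sum h(u^{[a]})t^a$, is a subalgebra. It is a Hopf algebra, with coproduct $t\mapsto s+t$ and antipode $t\mapsto -t$.

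Let $\Gamma=\Gamma_K$ be its spectrum. This is a unipotent affine group scheme whose finite-dimensional representations are the finite-dimensional $D$-modules. Those with $u_j=0$ for $j\ge r$ are the representations of its quotient $\mathbb G_{a(r)}=\operatorname{Spec}K[t^{1/p^{r-1}}]/(t^p)$.

### 2.2. The cone $\mathcal V(G)$

A homomorphism $\varphi:\Gamma_K\to G_K$ is the same as a point of $G(K\langle t\rangle)$ satisfying (2.1). For $h\in\mathcal O(G)$, let $u_j(h)$ be the coefficient of $t^{1/p^j}$ in $\varphi^*h$. These functionals lie in the convolution algebra $\operatorname{Hom}_k(\mathcal O(G),K)$, and they give the action of $D$ on $G$-modules. We have
$$u(h^{p^j})=u_j(h)^{p^j},\tag{2.2}$$
so $u$ determines $\varphi$.

Conversely, take any $k$-linear map $u:\mathcal O(G)\to K$ and define the $u_j$ by (2.2). They come from a homomorphism exactly when they commute, satisfy $u_j^p=0$, and satisfy
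$$u^{[c]}(hh')=\sum_{a+b=c}u^{[a]}(h)\,u^{[b]}(h').$$
In this sum we may bound $|a|$ and $|b|$ by the dimension of a subcoalgebra containing $h$ and $h'$. By (F), each condition is then a polynomial equation over $k$ in finitely many values of the $u_j$. By (2.2), a suitable $p$-power of it is a polynomial equation in values of $u$.

Thus there is a reduced closed subscheme
$$\mathcal V(G)\subseteq\operatorname{Spec}\operatorname{Sym}_k\mathcal O(G)\quad\text{with}\quad\mathcal V(G)(K)=\operatorname{Hom}(\Gamma_K,G_K)$$
for all $K$. It is functorial in $G$. It is a cone, since $t\mapsto\lambda t$ replaces $u$ by $\lambda u$. For a $G$-module $V$, write $u_V$ for the action of $u$ on $V_K$.

### 2.3. Supports

For a bounded complex $X$ of $K[u]/u^p$-modules, let $\widehat H(X)$ be the cohomology of the total complex of
$$\cdots\to X\xrightarrow{u}X\xrightarrow{u^{p-1}}X\xrightarrow{u}\cdots.$$
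This is a cohomological functor, and it commutes with filtered colimits of modules. It vanishes on a module exactly when the module is free. It vanishes on a finite-dimensional complex exactly when the complex is perfect.

**Lemma 2.1.** *Each $\mathcal P_\varphi$ is a prime ideal. Each $\operatorname{supp}X$ is closed, finitely defined and invariant, and it contains $0$ if $X\ne0$.*

*Proof.* For the first claim it suffices to treat the subcategory $\mathcal P\subset\mathcal K(\Gamma)$ of complexes that are perfect over $K[u]/u^p$. It is proper and thick. Since $\mathbf 1$ generates $\mathcal K(\Gamma)$, every thick subcategory is an ideal.

Suppose $X\otimes Y\in\mathcal P$. Let $W$ be the complex $X\otimes_KY$ with each $u_j$ acting as $u_j\otimes1+1\otimes u_j$. Both $X$ and $Y$ are built from $\mathbf 1$, so $W\in\langle X\rangle\cap\langle Y\rangle$. Hence $W\otimes W\in\langle X\otimes Y\rangle$, and so $W\in\mathcal P$. Over $K[u]/u^p$ with $u$ primitive, a tensor product of two non-free Jordan blocks has dimension prime to $p$, so it is not free. Passing to the stable category, we conclude that $X$ or $Y$ lies in $\mathcal P$.

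The condition $\widehat H(X)\ne0$ says that a 2-periodic complex of finite-dimensional spaces is not exact. This is a closed condition given by finitely many equations in the minors of its differentials. The remaining assertions are clear. ∎

In particular, $\operatorname{supp}(X\otimes Y)=\operatorname{supp}X\cap\operatorname{supp}Y$.

## 3. Detection of nilpotence

In this section $G$ is of finite type over an algebraically closed field, which we allow ourselves to enlarge. For a morphism $f$, put
$$\operatorname{Nil}(f)=\{Z: f^{\otimes n}\otimes Z=0\text{ for some }n\}.$$
This is an ideal [Ba10, Prop. 2.12]. Membership in it is unaffected by field extension. By duality, it suffices to prove Theorem B for morphisms $f:\mathbf 1\to Y$.

### 3.1. A prime with rational coordinates

**Lemma 3.1.** *Let $g:\mathbf 1\to Y$ be a morphism and let $y\in H^2(G,K)$. If $Z\otimes\operatorname{cone}(y)\in\operatorname{Nil}(g)$, then some $g^{\otimes n}\otimes Z$ is a multiple of $y$. If moreover $Z\in\operatorname{Nil}(yg)$, then $Z\in\operatorname{Nil}(g)$.*

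*Proof.* Under composition, $\bigoplus_n\operatorname{Hom}^*(Z,Y^{\otimes n}\otimes Z)$ is an algebra on which $y$ acts centrally. Let $\eta=g\otimes Z$. For large $n$, the composite of $\eta^n$ with $Y^{\otimes n}\otimes Z\to Y^{\otimes n}\otimes Z\otimes\operatorname{cone}(y)$ vanishes. Hence $\eta^n=yh$ for some $h$. If $y^m\eta^m=0$, then $\eta^{nm+m}=h^my^m\eta^m=0$. ∎

The next proof adapts the generic-point argument of [BCR96].

**Lemma 3.2.** *Let $f:\mathbf 1\to Y$ be non-nilpotent. Let $x_1,x_2,\dots$ be a finite or infinite sequence of cohomology classes of degree $2$. After a field extension, there are scalars $c_i\in K$ and a prime $\mathcal Q\supseteq\operatorname{Nil}(f)$ such that, for every homogeneous polynomial $q$ over $K$,*
$$\operatorname{cone}(q(x))\notin\mathcal Q\iff q(c)=0.$$

*Proof.* We use two standard facts. First, an ideal disjoint from a multiplicative family of objects lies in a prime disjoint from that family [Ba05, Lemma 2.2]. Second, for a prime $\mathcal Q$, the classes $y$ with $\operatorname{cone}(y)\notin\mathcal Q$ are the homogeneous elements of a prime ideal $\rho(\mathcal Q)$ of the cohomology ring [Ba10, Thm. 5.3].

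Put $Z_n=\bigotimes_{i\le n}\operatorname{cone}(x_i)$. If no $Z_n$ lies in $\operatorname{Nil}(f)$, choose $\mathcal Q$ avoiding all of them and take $c=0$.

Otherwise let $n\ge1$ be minimal with $Z_n\in\operatorname{Nil}(f)$. Put $s=x_n$ and $g=sf$. Lemma 3.1 gives $Z_{n-1}\notin\operatorname{Nil}(g)$. Note that $\operatorname{cone}(s)\in\operatorname{Nil}(g)$.

*Claim.* If $Z\notin\operatorname{Nil}(g)$ and $x$ has degree $2$, then after a field extension there is a scalar $c$ with $Z\otimes\operatorname{cone}(x-cs)\notin\operatorname{Nil}(g)$.

Suppose not. Take $c=w$ transcendental, and put $H=\operatorname{Hom}^*(Z,Y^{\otimes m}\otimes Z)$ with $m$ large. Apply Lemma 3.1 over $K(w)$ and clear denominators. We obtain
$$r(w)\,(g^{\otimes m}\otimes Z)=(x-ws)\,h(w)\quad\text{in }H[w],$$
with $0\ne r\in K[w]$. Invert $s$ and substitute $w=x/s$. This shows that a nonzero binary form in $x$ and $s$ kills $g^{\otimes m}\otimes Z$. Up to a scalar, that form is a product $y_1\cdots y_d$ in which each $y_i$ is $s$ or some $x-cs$.

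Thus $Z\in\operatorname{Nil}(y_1\cdots y_dg)$, and $Z\otimes\operatorname{cone}(y_i)\in\operatorname{Nil}(g)$ for all $i$. Lemma 3.1 removes the factors one at a time and gives $Z\in\operatorname{Nil}(g)$. This contradiction proves the claim.

Set $c_i=0$ for $i<n$ and $c_n=1$. Starting with $Z_{n-1}$, apply the claim successively to $x_{n+1},x_{n+2},\dots$, and take the union of the fields. We obtain a prime $\mathcal Q\supseteq\operatorname{Nil}(g)\supseteq\operatorname{Nil}(f)$ such that $\rho(\mathcal Q)$ contains every $x_i-c_is$ but not $s$. Finally, $q(x)\equiv q(c)s^{\deg q}$ modulo $\rho(\mathcal Q)$. ∎

### 3.2. Unipotent groups

Let $M=\operatorname{Hom}(G,\mathbb G_a)=H^1(G,K)$ be the space of primitive elements of $\mathcal O(G)$. It has a countable basis $(m_i)$. Write $Fm$ for the $p$-th power of $m$ in $\mathcal O(G)$.

The ring $H^*(G,K)$ carries natural $p$-semilinear Steenrod operations satisfying the Cartan formulas [Ma, §11; SFB, §1]. For $p$ odd, put $x_m=\beta P^0m$. Then
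$$P^0m=Fm,\qquad P^0x_m=x_{Fm},\qquad P^1x_m=x_m^p,$$
and all the other operations $P^i$ and $\beta P^i$ vanish on $m$ and $x_m$. For $p=2$, let $x_m$ be the cup square of $m$.

In both cases $m\mapsto x_m$ is additive and $p$-semilinear. The total operation $P$ (the total square if $p=2$) satisfies
$$Px_m=x_{Fm}+x_m^p.\tag{3.1}$$
Let $S$ be the polynomial ring on the symbols $x_{m_i}$. We regard its elements as functions on $M^*$ by setting $x_m(\ell)=\ell(m)^p$.

The group $G$ is elementary exactly when $M$ generates $\mathcal O(G)$. In that case [MM, §6],
$$\mathcal O(G)=\operatorname{Sym}(M)/(m^p-Fm),\tag{3.2}$$
and the monomials in the $m_i$ with exponents less than $p$ form a basis. Those involving only $m_1,\dots,m_n$ span a subcoalgebra dual to
$$A_n=K[v_1,\dots,v_n]/(v_i^p).$$
Hence the cohomology of an elementary group is $\varinjlim\operatorname{Ext}^*_{A_n}(K,K)$. This is $\Lambda(M)\otimes S$ for $p$ odd, and $\operatorname{Sym}(M)$ for $p=2$.

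Call $\ell\in M^*$ *faithful* if for every $m\ne0$ there is an $i\ge0$ with $\ell(F^im)\ne0$. The following lemma is a version of Serre's theorem [Se].

**Lemma 3.3.** *Let $G$ be unipotent and let $J=\ker(S\to H^*(G,K))$. If $J$ vanishes at a faithful $\ell$, then $G$ is elementary.*

*Proof.* We first show that $J=0$. Define a $p^{-1}$-semilinear operator $\theta$ on $M^*$ by $(\theta\ell')(m)=\ell'(Fm)^{1/p}$. Checking on generators with (3.1) gives
$$(Pq)(\ell')=q(\ell'+\theta\ell')^p\qquad(q\in S).$$
The ideal $J$ is homogeneous and stable under $P$. So its zero set $\Sigma$ is stable under scalars and under $1+\theta$.

We claim that $\sum_{i=0}^nc_i\theta^i\ell\in\Sigma$ whenever $c_0\ne0$. We induct on $n$, and may assume $n\ge1$ and $c_n\ne0$. The polynomial $\sum_i(-1)^i(\lambda c_i)^{p^i}$ in $\lambda$ has a nonzero root. After rescaling, we may therefore assume $\sum(-1)^ic_i^{p^i}=0$. Define $d_0=c_0$ and $d_i=c_i-d_{i-1}^{1/p}$. Then $d_n=0$, and
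$$\sum_{i\le n}c_i\theta^i\ell=(1+\theta)\sum_{i<n}d_i\theta^i\ell\in\Sigma.$$
This proves the claim.

Since $\ell$ is faithful, the $\theta^i\ell$ span the dual of every finite-dimensional subspace $M_0\subseteq M$. So $\Sigma$ has dense image in every $M_0^*$, and $J=0$.

Let $\bar G=G/N$ be the elementary quotient whose coordinate ring is generated by $M$. Suppose $N\ne1$. By unipotence, $H^1(N,K)^{\bar G}\ne0$. Since $H^1(\bar G,K)=H^1(G,K)$, the five-term exact sequence gives a nonzero $\alpha\in H^2(\bar G,K)$ that vanishes on $G$.

If $p=2$, then $0\ne\alpha^2\in J$, a contradiction. For $p$ odd, write $\alpha=\sum_{i=1}^ra_ib_i+x_m$ with $a_1,b_1,\dots,a_r,b_r\in M$ linearly independent. Since $J=0$, we have $r\ge1$. The Cartan formulas give
$$\beta P^1\beta P^0\alpha=\pm\sum_i\big(x_{a_i}^px_{Fb_i}-x_{b_i}^px_{Fa_i}\big)\in J=0.$$
Extend the $a_i,b_i$ to a basis of $M$. Distinct ordered pairs of variables $(y,y')$ give distinct monomials $y^py'$, so $Fa_1=Fb_1=0$. Some nonzero combination of $a_1$ and $b_1$ is then killed by both $\ell$ and $F$. This contradicts faithfulness. ∎

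Let $\tau$ be the coordinate of $\mathbb G_a$. Let $L_r\subset K[\tau]$ be the submodule of polynomials of degree less than $p^r$. Multiplication gives $L_r\cong\bigotimes_{i<r}(F^i)^*L_1$.

Up to a nonzero scalar, $x_\tau$ is the periodicity class of $A_1$. It is represented by $0\to K\to L_1\xrightarrow{d/d\tau}L_1\to K\to0$. Therefore
$$\operatorname{cone}(x_m)\in\langle m^*L_1\rangle.\tag{3.3}$$

**Lemma 3.4.** *If $f:\mathbf 1\to Y$ is nilpotent on the kernel of $m:G\to\mathbb G_a$, then $m^*L_r\in\operatorname{Nil}(f)$ for some $r$.*

*Proof.* Let $Q$ be the image of $m$. By Shapiro's lemma, some $f^{\otimes n}$ vanishes in $H^0(G,Y^{\otimes n}\otimes\mathcal O(Q))$. If $Q=\mathbb G_a$, then $\mathcal O(Q)=\bigcup L_r$. Otherwise $Q$ is the kernel of an additive polynomial, and $\mathcal O(Q)\cong L_r$ for some $r$.

In either case $f^{\otimes n}$ vanishes in $H^0(G,Y^{\otimes n}\otimes m^*L_r)$ for some $r$. Hence it factors through $Y^{\otimes n}\otimes m^*\xi$, where $\xi:(L_r/K)[-1]\to\mathbf 1$ is the connecting map.

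Put $q=p^r$. It suffices to show that $\xi^{\otimes q}\otimes L_r=0$. We work with graded $\mathbb G_a$-modules, where $\deg\tau=1$. Let $B=K[\tau^q]$. The module $L_r\otimes B\cong K[\tau]$ is injective. So $L_r$ has an injective resolution with $i$-th term $L_r\otimes B\otimes(B/K)^{\otimes i}$.

The $q$-th term lies in degrees at least $q^2$, whereas $(L_r/K)^{\otimes q}\otimes L_r$ lies in degrees at most $q^2-1$. Thus the graded $\operatorname{Ext}^q$ group containing $\xi^{\otimes q}\otimes L_r$ is zero. ∎

### 3.3. General groups

The next lemma is an algebraic form of Quillen's descent along projective bundles [Qu]. A related reduction to gerbes is used in [La].

**Lemma 3.5.** *Let $V\ne0$ be a finite-dimensional $G$-module. If $f:\mathbf 1\to Y$ is nilpotent on the stabilizer of every geometric point of $\mathbb P(V)$, then $f$ is nilpotent.*

*Proof.* Let $\mathcal X=[\mathbb P(V)/G]$, a noetherian algebraic stack. For a bounded complex $\mathcal F$ of quasi-coherent sheaves, put
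$$h(\mathcal F)=\varinjlim_nH^*(\mathcal X,\mathcal F\otimes Y^{\otimes n}),$$
with transition maps given by $f$. This functor is cohomological and commutes with filtered colimits of sheaves. Since $H^*(\mathcal X,Y^{\otimes n})=H^*(G,Y^{\otimes n})$, it suffices to show that $h=0$.

We use noetherian induction on a closed subset containing the support of a sheaf $\mathcal F$. By colimits and extensions, we may assume that $\mathcal F$ is a sheaf on the corresponding reduced closed substack $\mathcal Z\neq\emptyset$.

There is a nonempty open substack $j:\mathcal U\to\mathcal Z$ that is a gerbe over an integral affine scheme $\operatorname{Spec}B$ [LMB, Thm. 11.5]. Its geometric generic fibre is the classifying stack of a stabilizer, so some $f^{\otimes n}$ vanishes there. By flat base change, $f^{\otimes n}$ vanishes on $\mathcal U$ after we invert a nonzero element of $B$.

It follows that $h(Rj_*j^*\mathcal F)=0$. The cone of $\mathcal F\to Rj_*j^*\mathcal F$ is bounded, and its cohomology sheaves are supported on $\mathcal Z\setminus\mathcal U$. So $h$ kills this cone by induction. ∎

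**Proof of Theorem B.** Let $f$ be non-nilpotent, and suppose that $f$ is nilpotent on every proper subgroup after every field extension. We claim that $G$ is elementary.

By Lemma 3.5, $G$ has no simple module of dimension greater than one. It has no nontrivial character either, since restriction to the kernel of a character is injective on cohomology. So $G$ is unipotent.

Apply Lemma 3.2 to the classes $x_{m_i}$. This gives a prime $\mathcal Q\supseteq\operatorname{Nil}(f)$ and a functional $\ell$ defined by $\ell(m_i)^p=c_i$. The ideal $J$ vanishes at $\ell$, because the cone of a zero class is not in $\mathcal Q$.

Let $0\ne m\in M$. By Lemma 3.4, some $m^*L_r$ lies in $\mathcal Q$. Since $\mathcal Q$ is prime, so does some $(F^im)^*L_1$. By (3.3), $\operatorname{cone}(x_{F^im})\in\mathcal Q$, which means $\ell(F^im)\ne0$. Thus $\ell$ is faithful, and Lemma 3.3 proves the claim.

Now start with any non-nilpotent $f$. As long as the group is not elementary, the claim lets us extend the field and pass to a proper subgroup on which $f$ is non-nilpotent. This process stops. Otherwise, over the union of the fields, we would have an infinite strictly decreasing chain of closed subschemes of a noetherian scheme. ∎

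## 4. Supports determine ideals

We use the known classification for elementary abelian $p$-groups in the following form [Ca, AS, BCR97, CI].

**(T)** *Let $\mathfrak m$ be the maximal ideal of $A_n$, and let $X,Y\in D^b(\operatorname{mod}A_n)$. For $v\in\mathfrak m\setminus\mathfrak m^2$, whether $X$ is perfect over $K[v]$ depends only on $v$ modulo $\mathfrak m^2$. If $Y\ne0$, and $X$ is perfect over $K[v]$ whenever $Y$ is, then $X$ lies in the thick subcategory generated by $Y$.*

The case $Y=A_n$ is Dade's lemma.

**Proof of Theorem A(1).** Lemma 2.1 gives one direction. Assume $\operatorname{supp}X\subseteq\operatorname{supp}Y$. If $Y=0$ then $X=0$, so assume $Y\ne0$.

*Elementary groups over $K$.* For $\ell\in M^*$, the map
$$m\longmapsto\sum_{j\ge0}\ell(F^jm)^{1/p^j}\,t^{1/p^j}$$
is linear and commutes with $p$-th powers. Its values are primitive elements of $\mathcal O(\Gamma)$, being matrix coefficients of two-dimensional $D$-modules. By (3.2), it defines a point of $\mathcal V(G)$ with $u|_M=\ell$.

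The complexes $X$ and $Y$ are complexes of $A_n$-modules for some $n$. As $\ell$ varies, the image of $u$ runs through all of $\mathfrak m/\mathfrak m^2$. Apply (T), followed by the exact functor $D^b(\operatorname{mod}A_n)\to\mathcal K(G)$. This gives $X\in\langle Y\rangle$.

*Groups of finite type.* Let $\xi:W\to\mathbf 1$ be the fibre of the coevaluation $\mathbf 1\to Y\otimes Y^\vee$. We have $\operatorname{Nil}(\xi)=\langle Y\rangle$, as in [Ba18]. Indeed, $\xi\otimes Y=0$. Conversely, if $\xi^{\otimes n}\otimes Z=0$, then $Z$ is a summand of $\operatorname{cone}(\xi^{\otimes n})\otimes Z\in\langle Y\rangle$.

Hence $X\in\langle Y\rangle$ if and only if $\xi\otimes X$ is tensor-nilpotent. The same equivalence holds after restriction and field extension. The elementary case and Theorem B now give the result.

*General groups.* Write $G=\varprojlim G_i$, with the $G_i$ quotients of finite type. Then $\mathcal V(G)=\varprojlim\mathcal V(G_i)$, and $X$ and $Y$ are inflated from some $G_i$. The constructible set $\operatorname{supp}X\setminus\operatorname{supp}Y\subseteq\mathcal V(G_i)$ has empty preimage in the limit. By compactness of the constructible topology, it has empty preimage in some $\mathcal V(G_j)$. So $X\in\langle Y\rangle$ over $G_j$, and hence over $G$. ∎

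## 5. The support of the Steinberg module

For an $n$-dimensional vector space $V$, let $\mathrm{St}_V$ be the simple $GL(V)$-module of highest weight $(p-1)(n-1,\dots,1,0)$. It is defined over $\mathbb F_p$. We use the following facts [Ja, II.3.18, II.10.2].

* It has dimension $p^{n(n-1)/2}$.
* Its character is a monomial times $\prod_{\alpha>0}(1+e^\alpha+\dots+e^{(p-1)\alpha})$.
* It is simple and projective over the restricted enveloping algebra of $\mathfrak{gl}(V)$. In particular, every nonzero $z\in\mathfrak{gl}(V)$ with $z^p=0$ acts freely on it.

A $D$-module structure on $V$ is a homomorphism $\Gamma\to GL(V)$, so it makes $\mathrm{St}_V$ a $D$-module. The operator $u$ on $\mathrm{St}_V$ generally involves several of the operators $u_j$ on $V$. Nevertheless, only $u_0$ matters for freeness. For large $p$, compare Sobaje's computations over Frobenius kernels [So].

**Proposition 5.1.** *For every finite-dimensional $D$-module $V$, the operator $u$ acts freely on $\mathrm{St}_V$ if and only if $u_V\ne0$.*

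*Proof.* Call $V$ *singular* if $u$ does not act freely on $\mathrm{St}_V$. By (F), the operator $u$ on $\mathrm{St}_V$ is a polynomial in the entries of $u_0,\dots,u_r$ on $V$, with $r$ depending only on $\dim V$. So singularity is a closed condition on these finitely many matrices. It is invariant under the scaling $u_j\mapsto\lambda^{1/p^j}u_j$.

*Step 1: $V\oplus V'$ is singular if and only if both $V$ and $V'$ are.*

Let $L=GL(V)\times GL(V')$. Let $\mathfrak n^\pm$ be the two off-diagonal blocks of $\mathfrak{gl}(V\oplus V')$. The top weight space $S_0$ of $\mathrm{St}_{V\oplus V'}$ for the centre of $L$ is killed by $\mathfrak n^+$. It is the simple $L$-module with the same highest weight [Ja, II.2.11]. So it is $\mathrm{St}_V\otimes\mathrm{St}_{V'}$, up to a character.

Let $U$ be the restricted enveloping algebra of $\mathfrak n^-$. By simplicity, the $L$-map $U\otimes S_0\to\mathrm{St}_{V\oplus V'}$ is onto. Comparing dimensions shows that it is an isomorphism. The module $U$ has a trivial summand, and $\Gamma$ has no nontrivial characters. So the assertion follows from Lemma 2.1.

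*Step 2: quotients of singular modules are singular.*

If $V'\subseteq V$ is a submodule, conjugation by a cocharacter degenerates $V$ to $V'\oplus V/V'$. Now use closedness and Step 1.

*Step 3: if $u_V=0$, then $V$ is singular.*

Since only finitely many $u_j$ matter, we may assume $u_j=0$ for $j>r$. Then $V$ is a quotient of a sum of copies of
$$R=K[u_1,\dots,u_r]/(u_j^p).$$
By Steps 1 and 2, it suffices to treat $R$.

Put $q=p^r$, and grade $R$ by $\deg u_j=p^{r-j}$. Then $R$ has dimension one in each of the degrees $0,\dots,q-1$. The corresponding cocharacter $\chi$ satisfies $\chi(\lambda)\varphi_R(t)\chi(\lambda)^{-1}=\varphi_R(\lambda^qt)$. Hence $\mathrm{St}_R$ is graded, and $u$ acts on it with degree $q$.

If $u$ acted freely, the Poincaré polynomial of $\mathrm{St}_R$ would be divisible by $1+y^q+\dots+y^{(p-1)q}$. It would then vanish at a primitive complex $pq$-th root of unity. But this polynomial is a monomial times
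$$\prod_{0\le i<j<q}\frac{1-y^{p(j-i)}}{1-y^{j-i}}.$$
It does not vanish at such a root, because $0<p(j-i)<pq$.

*Step 4: if $V$ is singular, then $u_V=0$.*

Let $C_j$ be the action of $u_j$ on $V$. Let $V^0$ be obtained from $V$ by replacing $C_0$ with $0$. By Steps 1 and 3, $V\oplus V^0$ is singular.

Conjugate by $\begin{pmatrix}1&-\epsilon^{-1}\\0&1\end{pmatrix}$ and then scale by $\epsilon\ne0$. We obtain singular modules with
$$u_0=\begin{pmatrix}\epsilon C_0&C_0\\0&0\end{pmatrix},\qquad u_j=\epsilon^{1/p^j}\begin{pmatrix}C_j&0\\0&C_j\end{pmatrix}\quad(j\ge1).$$
The finitely many relevant matrices are polynomial in a $p$-power root of $\epsilon$. So the module at $\epsilon=0$ is singular too.

For that module, $\varphi(t)=\exp(tz)$ with $z=\begin{pmatrix}0&C_0\\0&0\end{pmatrix}$. Thus $u$ acts on the Steinberg module as the Lie algebra element $z$. This action is free unless $z=0$. Hence $C_0=0$. ∎

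## 6. Realization

Let a group of finite type act on a projective scheme $T$. Write $R(T,\mathcal F)$ for the derived global sections of an equivariant quasi-coherent sheaf $\mathcal F$. This is a bounded complex of representations, and it commutes with field extension and with restriction to subgroups. If $\mathcal F$ is coherent, it is isomorphic to a bounded complex of finite-dimensional representations.

### 6.1. A fixed-point theorem

**Lemma 6.1.** *Let $H$ be a quotient of $\Gamma$ of finite type, and let $W$ be a finite-dimensional $H$-module. Let $T\subseteq\mathbb P(W)$ be an $H$-stable closed subscheme, and let $\mathcal F$ be an equivariant vector bundle on $T$. If $u$ acts freely on the fibre of $\mathcal F$ at every $H$-fixed $K$-point, then $R(T,\mathcal F)$ is perfect over $K[u]/u^p$.*

*Proof.* Call an equivariant quasi-coherent sheaf $\mathcal G$ *negligible* if $\widehat H(R(T,\mathcal F\otimes\mathcal G))=0$. Negligible sheaves are closed under filtered colimits. They also have the two-out-of-three property in short exact sequences. We show that every $\mathcal G$ is negligible.

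By noetherian induction, we may assume this for sheaves on proper $H$-stable closed subschemes of $T\neq\emptyset$. Let $A$ be the homogeneous coordinate ring of $T$, defined by the saturated ideal.

Let $a\in A_1$ be a nonzero invariant, and let $\iota:T_a\to T$ be the affine open subscheme where $a$ is invertible. The kernel and cokernel of $\mathcal G\to\iota_*\iota^*\mathcal G$ are unions of subsheaves killed by powers of $a$, so they are negligible. It therefore suffices to find one such $a$ for which $u$ acts freely on
$$N=H^0(T_a,\mathcal F\otimes\mathcal G).$$

*Suppose $H$ acts trivially on $A_1$.* Choose any $a\ne0$. The operator $u$ is $\mathcal O_T$-linear and acts freely on the fibres of $\mathcal F$ at closed points. By Nakayama's lemma and a count of ranks, $\mathcal F$ is locally free over $\mathcal O_T[u]/u^p$.

Thus $\widehat H(N)=0$ when $H$ acts trivially on $\mathcal G$. Since $H$ is unipotent, every $\mathcal G$ has an exhaustive filtration whose quotients have trivial action. So $\widehat H(N)=0$ in general.

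*Suppose $H$ acts nontrivially on $A_1$.* Choose $b\in A_1$ that is not invariant but is invariant modulo $A_1^H$. Then all the $u_ib$ are invariant, and some $a=u_jb$ is nonzero. The coaction sends $b$ to $b+\sum_i(u_ib)t^{1/p^i}$. So it sends the function $\beta=(b/a)^{p^j}$ on $T_a$ to
$$\beta+t+\sum_{i\ge1}e_it^{1/p^i},\qquad e_i=(u_{i+j}b/a)^{p^j}.$$
The functions $e_i$ are invariant. Taking the coefficient of $t$ in the coaction on a product gives the following identity of operators on $N$:
$$u\beta-\beta u=1+\nu,\qquad\nu=\sum_{i\ge1}e_i\,u^{[1-p^{-i}]}.$$
The sum is finite on each vector, since $|1-p^{-i}|=i(p-1)$. The operator $\nu$ commutes with $u$ and satisfies $\nu^p=0$.

Hence $\sigma=\beta(1+\nu)^{-1}$ satisfies $u\sigma-\sigma u=1$. If $un=0$, it follows that $u^{p-1}\sigma^{p-1}n=(p-1)!\,n$. So $\ker u=\operatorname{im}u^{p-1}$, and $N$ is free. ∎

### 6.2. Modules with prescribed support

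The construction uses kernel bundles of the kind introduced by Friedlander and Pevtsova [FP11].

**Proposition 6.2.** *Let $V$ be a finite-dimensional $G$-module. Let $\Omega\subseteq\operatorname{End}(V)$ be a nonempty $G$-stable closed subscheme with homogeneous ideal, contained in the scheme $\{z^p=0\}$. Then some finite-dimensional $G$-module has support $\{\varphi:u_V\in\Omega\}$.*

*Proof.* We may replace $G$ by its image in $GL(V)$. Let $T\subseteq\mathbb P(\operatorname{End}V)$ be the projectivization of $\Omega$. The Lie algebra action defines an equivariant map
$$\Theta:\mathrm{St}_V\otimes\mathcal O_T\to\mathrm{St}_V\otimes\mathcal O_T(1),$$
whose fibre at $[z]$ is the action of $z$.

Locally, $\Theta$ is an endomorphism with $\Theta^p=0$ that acts freely on every geometric fibre. So $\mathrm{St}_V\otimes\mathcal O_T$ is locally free over $\mathcal O_T[\Theta]/\Theta^p$. Therefore $\mathcal E=\ker\Theta$ is an equivariant vector bundle, with fibre $\ker(z\mid\mathrm{St}_V)$ at $[z]$. Put
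$$R_m=R\big(T,\mathcal End(\mathcal E)(m)\big)\in\mathcal K(G).$$

Fix $\varphi\in\mathcal V(G)(K)$, and extend scalars to $K$. Let $[z]$ be a $\Gamma$-fixed point of $T$. Since $\Gamma$ is unipotent, it fixes $z$ itself. So $z$ commutes with all the $u_j$, both on $V$ and on $\mathrm{St}_V$.

For $c\in K$, replacing $u_V$ by $u_V+cz$ gives a new $D$-module structure on $V$. Its series is $\varphi_V(t)\exp(ctz)$. The second factor involves only integral powers of $t$. Hence the coefficient of $t$ in the action of this series on $\mathrm{St}_V$ is exactly $u+cz$. Proposition 5.1 gives
$$u+cz\text{ acts freely on }\mathrm{St}_V\iff u_V+cz\ne0.\tag{6.1}$$

*Suppose $u_V\notin\Omega$.* For every fixed point $[z]$, the elements $u_V$ and $z$ are linearly independent. By (6.1) and Dade's lemma, $\mathrm{St}_V$ is free over $K[u,z]/(u^p,z^p)$. So $u$ acts freely on $\mathcal E_{[z]}$. By Lemma 2.1, it also acts freely on the fibre of $\mathcal End(\mathcal E)(m)$. Lemma 6.1 now shows that $R_m\in\mathcal P_\varphi$ for all $m$.

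*Suppose $0\ne u_V\in\Omega$.* Put $z=u_V$. The point $[z]$ is fixed, because $D$ is commutative. By (6.1) with $c=-1$, the module $\mathrm{St}_V$ is not free over $K[u,z]/(u^p,z^p)$.

It follows that $u$ does not act freely on $\mathcal E_{[z]}$. Otherwise the socle of $\mathrm{St}_V$ over this algebra would have dimension $p^{-2}\dim\mathrm{St}_V$. Then $\mathrm{St}_V$ would equal its injective hull, and so be free.

The identity section and restriction to $[z]$ give maps
$$\mathbf 1\to R_0\to\operatorname{End}(\mathcal E_{[z]})$$
in $\mathcal K(\Gamma)$. Their composite is the coevaluation, so $\mathcal E_{[z]}$ is a retract of $R_0\otimes\mathcal E_{[z]}$. Hence $R_0\notin\mathcal P_\varphi$.

Together with Proposition 5.1, these two cases show that $\mathrm{St}_V\oplus R_0$ has the required support. They also show that every $\operatorname{supp}R_m$ is contained in it.

To obtain a module, let $d=\dim\operatorname{End}V$. The equivariant Koszul complex on $\mathbb P(\operatorname{End}V)$ gives $R_m\in\langle R_{m+1}\oplus\dots\oplus R_{m+d}\rangle$. By induction, this ideal contains $R_0$ for every $m\ge0$. So
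$$\mathrm{St}_V\oplus R_{m+1}\oplus\dots\oplus R_{m+d}$$
has the required support. For large $m$ it is a module, by Serre vanishing. ∎

**Corollary 6.3.** *Every closed invariant subset $\Sigma\subseteq\mathcal V(G)$ is an intersection of supports of finite-dimensional modules.*

*Proof.* The empty set is the support of $0$, so assume $\Sigma\ne\emptyset$. Give $\Sigma$ its reduced structure, and let $\varphi\notin\Sigma$.

Some polynomial in finitely many coordinates $u(h)$ vanishes on $\Sigma$ but not at $\varphi$. These functions $h$ are matrix coefficients of a single finite-dimensional module $V$. So $u_V(\varphi)$ lies outside the closure of $u_V(\Sigma)$.

Let $\Omega$ be the scheme-theoretic image of
$$G\times\Sigma\to\operatorname{End}V,\qquad(g,u)\mapsto gu_Vg^{-1}.$$
It is $G$-stable, has homogeneous ideal, and lies in $\{z^p=0\}$. Since $\Sigma$ is invariant, its underlying set is the closure of $u_V(\Sigma)$. Proposition 6.2 gives a module whose support contains $\Sigma$ but not $\varphi$. ∎

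### 6.3. End of the proof of Theorem A

(2) Lemma 2.1 gives one direction. Conversely, a finitely defined closed invariant set has quasi-compact complement. By Corollary 6.3, it is a finite intersection of supports of modules. It is therefore the support of their tensor product.

(3) Let $\mathcal I$ be an ideal, and suppose $\operatorname{supp}X\subseteq\bigcup_{Y\in\mathcal I}\operatorname{supp}Y$. All these supports are constructible, so finitely many of them cover $\operatorname{supp}X$. By (1), $X\in\mathcal I$. Thus an ideal is determined by its support. By (2), every union of the stated kind occurs.

(4) Let $\mathcal Q$ be a prime. Consider the constructible sets
$$\operatorname{supp}X\setminus\operatorname{supp}Y\qquad(X\notin\mathcal Q,\ Y\in\mathcal Q).$$
They are nonempty by (1). They are closed under finite intersections, as one sees by using $X\otimes X'$ and $Y\oplus Y'$. By compactness they have a common point $\varphi$, and then $\mathcal Q=\mathcal P_\varphi$.

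Closed subsets of the spectrum are by definition intersections of supports. By Lemma 2.1 and Corollary 6.3, their preimages are exactly the closed invariant sets. Finally, $\mathcal P_\varphi\subseteq\mathcal P_\psi$ means that every support containing $\psi$ contains $\varphi$. ∎

## 7. Consequences

**Corollary 7.1 (Classical groups).** *Let $G$ be $GL_n$ or $SL_n$, or let $p$ be odd and $G$ be $Sp_{2n}$ or $SO_n$. The geometric points of $\mathcal V(G)$ are the sequences $(C_j)_{j\ge0}$ of commuting elements of $\operatorname{Lie}G$ with $C_j^p=0$. The ideals of $\mathcal K(G)$ correspond to unions of sets*
$$\{(C_j):(C_0,\dots,C_r)\in\Sigma\},$$
*where $r\ge0$ and $\Sigma$ is a closed set of tuples, stable under conjugation and under $(C_j)\mapsto(\lambda^{p^{r-j}}C_j)$. Moreover, $X\in\langle Y\rangle$ if and only if this holds over every Frobenius kernel of $G$.*

*Proof.* For $GL_n$, the description of the points is §2.1. Determinants impose no condition, since $\Gamma$ has no nontrivial characters. Preserving a bilinear form means $\varphi(t)^*=\varphi(-t)$, which says that $C_j^*=-C_j$ for all $j$.

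By (F) and (2.2), the entries of the $C_j$ define the topology of $\mathcal V(G)$. Every finite tuple extends by zeros to a point. So the classification follows from Theorem A.

For large $r$, replacing $C_j$ by zero for all $j\ge r$ does not affect membership in $\operatorname{supp}X$ or $\operatorname{supp}Y$. The resulting point factors through $G_{(r)}$. This gives the last assertion. ∎

For $G$ of finite type, (2.2) shows that $\mathcal V(G_{(r)})$ is the closed subset of $\mathcal V(G)$ where $u_j=0$ for $j\ge r$. As a space, it is the variety $V_r(G)$ of homomorphisms $\mathbb G_{a(r)}\to G$. Our supports restrict to the support varieties of [SFB].

Friedlander's support of a finite-dimensional module is the projectivized union of these restrictions over all $r$. So Theorem A(2) determines which subsets of his support space are realized by such modules. It also gives the following equivariant form of Carlson's theorem.

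**Corollary 7.2 (Realization on Frobenius kernels).** *Let $G$ be of finite type. Every closed conical $G$-stable subset of $V_r(G)$ is the $G_{(r)}$-support variety of a finite-dimensional $G$-module.*

*Proof.* Apply Corollary 6.3. Since $V_r(G)$ is noetherian, finitely many of the resulting modules cut out the subset in $V_r(G)$. Take their tensor product. ∎

**Example 7.3 (Frobenius kernels do not suffice in general).** Let $p$ be odd. Let $G=\mathbb A^2$, with multiplication
$$(a,b)(a',b')=(a+a',\,b+b'+a^pa').$$
This group is smooth, connected and unipotent. Put $m=a^p$ and $L=m^*L_1$.

Along any homomorphism $\mathbb G_{a(r)}\to G_K$, commutativity gives $a(s)^pa(t)=a(t)^pa(s)$. So $a^p$ is a scalar multiple of $a$, and comparing lowest terms gives $a^p=0$. Thus $L$ has full support on every $G_{(r)}$, and generates $\mathcal K(G_{(r)})$ as an ideal.

However, the element $(1,0)$ has order $p$ and acts freely on $L$. Hence $\langle L\rangle\ne\mathcal K(G)$. So supports defined by Frobenius kernels alone cannot classify ideals, even for smooth connected groups.

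Finally, let $P_*=\mathbb F_p[\xi_1,\xi_2,\dots]$ be the dual of the algebra of Steenrod reduced powers. Its spectrum $U$ is the group of series $x+\sum\xi_ix^{p^i}$ under composition. So $\mathcal V(U)(K)$ consists of the series
$$\Phi_t(x)=x+\sum_{i\ge1}\xi_i(t)\,x^{p^i},\qquad\xi_i(t)\in K\langle t\rangle,\qquad\Phi_{s+t}=\Phi_s\circ\Phi_t.$$

**Corollary 7.4 (Reduced powers).** *For every prime $p$, consider the thick subcategories of the bounded derived category of finite-dimensional graded $P_*$-comodules that are closed under shifts of grading. They correspond bijectively to unions of finitely defined closed subsets of $\mathcal V(U)$, each stable under $t\mapsto\lambda t$ and under conjugation by invertible additive power series.*

*Proof.* Apply Theorem A to $U\rtimes\mathbb G_m$. Every homomorphism from $\Gamma$ lands in $U$. The shifts of the unit generate the category, so the subcategories in question are exactly the ideals. ∎

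For $p=2$ the classification is due to Litterell [Li], in different coordinates. For odd $p$ it appears to be new. The full odd-primary Steenrod algebra corresponds to a supergroup scheme and is not covered by Theorem A.
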